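\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\newcommand\Z{\mathbb Z}
\newcommand\F{\mathbb F}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\ev{\operatorname{ev}}

\title[Groups quasi-isometric to lamplighter groups]{The algebraic structure of groups quasi-isometric to lamplighter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Eskin, Fisher and Whyte showed that a finitely generated group quasi-isometric to the lamplighter group $L_q=\Z_q\wr\Z$ virtually acts properly and cocompactly on a Diestel-Leader graph. We determine the composition factors of such a group. It is virtually $H\rtimes\Z$, where $H$ has a finite invariant subnormal series in which every infinite factor is either the base group of a lamplighter with simple lamps, or the group of continuous maps from a minimal, eventually dendric subshift to a nonabelian finite simple group. All of these factors occur. We deduce that every group quasi-isometric to $L_2$, or to $L_q$ for a prime power $q$, is virtually nilpotent-by-cyclic. For general $q$, all groups quasi-isometric to $L_q$ are virtually solvable if and only if no nonabelian finite simple group has order dividing a power of $q$.
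\end{abstract}

\maketitle

\section{Introduction}

We study the finitely generated groups which have the large scale geometry of a Diestel-Leader graph $DL_2(q)$, or equivalently of a lamplighter group $L_q=\Z_q\wr\Z$. The graphs $DL_d(q)$ are horocyclic products of $d$ trees of valence $q+1$. They originate in \cite{DL}, and Bartholdi, Neuhauser and Woess in \cite{BNW} realize many of them as Cayley graphs of metabelian groups. Stein and Taback in \cite{ST} compute word length in these groups, and use it to find deep dead ends and infinitely many cone types. Their arguments take place in the graph, and so apply to every group with the same Cayley graph. This leads one to ask how much of the algebra of a group is determined by this geometry. Our subject is the classical case $d=2$.

For the closest relatives of the lamplighter groups, the corresponding question has an algebraic answer. A group quasi-isometric to $BS(1,n)$ is commensurable to it modulo a finite normal subgroup \cite{FM}, and a group quasi-isometric to Sol is virtually a lattice in Sol \cite{EFW2}. The quasi-isometric rigidity of the class of all virtually polycyclic groups is the subject of the recent preprint \cite{OAI}. For lamplighter groups the known answer is geometric: Eskin, Fisher and Whyte prove in \cite{EFW1,EFW2} that a group quasi-isometric to $L_q$ virtually acts properly and cocompactly on a Diestel-Leader graph. The automorphism group of this graph is very large, as it contains the full automorphism group of a rooted tree, and its cocompact lattices are varied. Dyubina's observation \cite{Dy} that the geometry of a wreath product forgets the algebra of its lamps shows that the nonsolvable group $A_5\wr\Z$ is quasi-isometric to $L_{60}$. Cornulier, Fisher and Kashyap in \cite{CFK} call these lattices {\em cross-wired lamplighters}, characterize them by the existence of a suitable pair of subgroups, and give examples which are not virtually wreath products; see also \cite{J,Y}. To our knowledge it has remained unknown whether a group quasi-isometric to $L_2$ must be virtually solvable, or even whether its torsion elements must have bounded order.

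Our main result, Theorem \ref{thm:series} together with Corollary \ref{cor:main}, is a Jordan-H\"older theorem for these groups. Every group quasi-isometric to $L_q$ is virtually $H\rtimes\Z$, where $H$ has a finite $\Z$-invariant subnormal series whose infinite factors are of two kinds. The first is the expected one, namely $\bigoplus_\Z S$ with $S$ a finite simple group. The second is the group $C(X,S)$ of continuous maps from a subshift $X$ to a nonabelian finite simple group $S$. The subshifts which appear are exactly the infinite minimal {\em eventually dendric} ones, a class from combinatorics on words \cite{BDD,DP} which contains the Sturmian subshifts and the codings of regular interval exchanges. For a concrete example, fix an irrational number $\theta$, take the right continuous step functions $\mathbb R/\Z\to A_5$ with jumps at multiples of $\theta$, and extend this group by the rotation through $\theta$. Groups of this form appear as groups of interval exchanges in \cite{DFG}. We show that this one is quasi-isometric to $L_{60}$, although every proper quotient of each of its finite index subgroups is cyclic.

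The structure theorem decides when solvability can be recognized from the geometry. We prove in Theorem \ref{thm:solvable} that all groups quasi-isometric to $L_q$ are virtually solvable if and only if no nonabelian finite simple group has order dividing a power of $q$. This holds for all $q<30$, for instance. They are all virtually nilpotent-by-cyclic if and only if $q$ is a prime power. In particular, {\em every finitely generated group quasi-isometric to $\Z_2\wr\Z$ is virtually an extension of a nilpotent $2$-group of finite exponent by $\Z$.} For every $q$ the group $H$ has finite exponent, so every group quasi-isometric to a lamplighter group satisfies a law. We do not attempt to classify the extensions by which the factors can be assembled.

The closest earlier algebraic result we know is due to Gr\"uninger, Horn and M\"uhlherr \cite{GHM}. In their work on Moufang twin trees they prove that a {\em $\Z$-system of prime order} is nilpotent of class at most two; in the terminology below these are lamp systems of a special form, of degree $p^2$. Our statements are modeled on the structure theorems of Kitchens for compact group shifts \cite{K} and of Gl\"ockner and Willis for locally compact contraction groups \cite{GW1,GW2}, and our induction on the degree follows the use of the module of an automorphism in \cite{GW1}. Those theorems do not apply directly, since the closure of $H$ in the automorphism group of a tree need not be a contraction group, and the factors $C(X,S)$ have no counterpart in them. The main step here is Theorem \ref{thm:quotients}, which produces many finite quotients of $H$. Roughly, if there were few, then shift invariance would make the indices along a series of derived type grow at most exponentially, which is impossible in large finite groups. The proofs do not use the classification of finite simple groups.

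\section{Background on Diestel-Leader graphs and lamp systems}
\label{sec:background}

Fix $q\geq 2$. Let $T_1$ and $T_2$ be trees oriented so that every vertex has one predecessor and $q$ successors, each with a height function $h$ onto $\Z$ which increases by one from a vertex to its successors. The vertices of $DL_2(q)$ are the pairs $(x,y)\in T_1\times T_2$ with $h(x)+h(y)=0$, and two pairs are adjacent when they are adjacent in both coordinates. This is a Cayley graph of $F\wr\Z$ for every group $F$ of order $q$. Since $L_q$ contains $\Z_q^k\wr\Z$ with index $k$, the graphs $DL_2(q)$ and $DL_2(m)$ are quasi-isometric whenever $q$ and $m$ {\em have a common power}, that is, $q^r=m^s$ for some $r,s\geq1$.

The only geometric input we need is the following. The first sentence is the rigidity theorem of \cite{EFW2}. The second follows, after passing to a subgroup of index at most two, from the description of $\Aut(DL_2(m))$ in \cite[Theorem 2.7]{BNW}.

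\begin{theorem}[\cite{EFW2,BNW}]\label{thm:EFW}
If a finitely generated group is quasi-isometric to $L_q$, then it has a finite index subgroup $\Gamma_0$ which acts properly and cocompactly by automorphisms on $DL_2(m)$, where $m$ and $q$ have a common power. We may assume that this action is induced by actions on the oriented trees $T_1$ and $T_2$, in which $g\in\Gamma_0$ changes all heights by constants $\Phi(g)$ and $-\Phi(g)$ respectively.
\end{theorem}

We translate this into algebra. Let $\alpha$ be an automorphism of a group $H$. A subgroup $K$ is {\em invariant} if $\alpha(K)=K$, and isomorphisms between groups with automorphisms are understood to be equivariant. We write $G'$ for the commutator subgroup of a group $G$.

\begin{definition}
For a subgroup $A\leq H$ and $i\leq j$, put $A_i=\alpha^i(A)$ and let $A_{[i,j]}$ be the product set $A_iA_{i+1}\cdots A_j$. We call $A$ a {\em lamp} if $A$ is finite, every $A_{[i,j]}$ is a subgroup, and $H$ is the union of these subgroups. If a lamp exists, then $(H,\alpha)$ is a {\em lamp system}.
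\end{definition}

A lamp system is countable and locally finite. If $A$ is a lamp then so is each $A_{[i,j]}$, and hence every finite subset of $H$ lies in a lamp.

\begin{definition}
A {\em frame} for $(H,\alpha)$ is a pair of subgroups $(U,V)$ such that $U_i=\alpha^i(U)$ and $V_j=\alpha^j(V)$ satisfy
\begin{enumerate}
\item $U_1$ is a finite index subgroup of $U_0$, and $V_0\leq V_1$,
\item $\bigcup_{i\in\Z}U_i=\bigcup_{j\in\Z}V_j=H$, and
\item $U_i\cap V_j$ is finite for all $i$ and $j$.
\end{enumerate}
\end{definition}

Frames, and Proposition \ref{prop:dictionary} below, are a variant of the characterization of lattices in \cite{CFK}. It is important for us that no condition on double cosets is imposed, because frames then pass to invariant subgroups, just as lamps pass to quotients.

\begin{lemma}\label{lemma:frame}
The pair $(H,\alpha)$ has a frame if and only if it has a lamp. More precisely:
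\begin{enumerate}
\item If $(U,V)$ is a frame and $\delta=[U_0:U_1]$, then for all large $n$ the group $A=U_0\cap V_n$ is a lamp, and for $i\leq j$
\begin{equation}\label{eq:standard}
A_{[i,j]}=U_i\cap V_{j+n}\qquad\text{and}\qquad |A_{[i,j]}|=|A|\,\delta^{j-i}.
\end{equation}
\item If $A$ is a lamp, then $U=\bigcup_nA_{[0,n]}$ and $V=\bigcup_nA_{[-n,0]}$ form a frame, with $H=VU$ and $[V_1:V_0]=[U_0:U_1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $n$ so large that $V_n$ contains a set of coset representatives for $U_1$ in $U_0$. Then $U_0=AU_1$, and so $U_0\cap V_{j+n}=A(U_1\cap V_{j+n})$ for $j\geq0$, with the second factor of index $\delta$. As $U_1\cap V_{j+n}=\alpha(U_0\cap V_{j-1+n})$, induction on $j$ gives \eqref{eq:standard} for $i=0$. The general case follows on applying $\alpha^i$, and shows that $A$ is a lamp.

For (2), we have $U_0=AU_1$, so $\delta=[U_0:U_1]=[A:A\cap U_1]$ is finite. The ratio $|A_{[0,n]}|/|A_{[1,n]}|=[A:A\cap A_{[1,n]}]$ equals $\delta$ for large $n$. Hence there is a constant $c$ with $|A_{[0,n]}|=c\delta^n$ for large $n$. In the same way $[V_1:V_0]$ is the eventual value of $|A_{[-n,1]}|/|A_{[-n,0]}|$, which is $\delta$. If $i\leq j$ and $n$ is large, then $A_{[-n,j]}A_{[i,n]}=A_{[-n,n]}$, and therefore
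$$|A_{[-n,j]}\cap A_{[i,n]}|=\frac{c\delta^{j+n}\cdot c\delta^{n-i}}{c\delta^{2n}}=c\delta^{j-i}.$$
So $U_i\cap V_j$ is finite for $i\leq j$, and for $i>j$ it is contained in $U_j\cap V_j$. The other assertions are immediate.
\end{proof}

We call the lamps in part (1) {\em standard}. If $A$ is standard, so is $A_{[0,m]}$ for $m \geq 0$. The {\em degree} of a lamp system is the integer
$$\delta(H)=\lim_{n\to\infty}|A_{[0,n]}|^{1/n}.$$
It does not depend on the lamp $A$, since any other lamp lies in some $A_{[-m,m]}$, and it equals $[U_0:U_1]$ for every frame. By \eqref{eq:standard}, $\delta(H)=1$ exactly when $H$ is finite.

\begin{lemma}\label{lemma:closure}
Every invariant subgroup $K$ of a lamp system $H$ is a lamp system. If $K$ is also normal, then $H/K$ is a lamp system and $\delta(H)=\delta(K)\delta(H/K)$.
\end{lemma}

\begin{proof}
If $(U,V)$ is a frame for $H$, then $(K\cap U,K\cap V)$ is a frame for $K$. The image of a lamp in $H/K$ is a lamp. Finally, $|U_0\cap V_n|$ is the product of $|K\cap U_0\cap V_n|$ and the order of the image of $U_0\cap V_n$ in $H/K$. Take $n$-th roots and use \eqref{eq:standard}.
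\end{proof}

\begin{proposition}\label{prop:dictionary}
A finitely generated group is quasi-isometric to $L_q$ if and only if it has a finite index subgroup $H\rtimes_\alpha\Z$, where $(H,\alpha)$ is a lamp system whose degree has a common power with $q$. Moreover, for any lamp system of degree $\delta\geq2$, the group $H\rtimes_\alpha\Z$ acts properly and vertex transitively on $DL_2(\delta)$.
\end{proposition}

\begin{proof}
Let $\Gamma_0$ and $m$ be as in Theorem \ref{thm:EFW}. By cocompactness $\Phi(\Gamma_0)=e\Z$ for some $e>0$. Let $H=\ker\Phi$, choose $t$ with $\Phi(t)=e$, and put $\alpha(g)=tgt^{-1}$. The element $t$ translates along an oriented line in each tree. Choose a vertex $(x_0,y_0)$ with both coordinates on these lines, and let $x_i=t^ix_0$ and $y_j=t^jy_0$. Then $x_i$ is an ancestor of $x_{i+1}$, and $y_{j+1}$ is an ancestor of $y_j$.

We claim that the stabilizers $U_i$ of $x_i$ and $V_j$ of $y_j$ in $H$ form a frame. Condition (1) holds since the trees are locally finite and an element fixing a vertex fixes its ancestors. Condition (2) holds since $g\in H$ fixes every common ancestor of a vertex and its image. For $j\geq0$, let $\Omega_j$ be the set of the $m^{ej}$ vertices $(x_0,y)$ of $DL_2(m)$ with $y$ a descendant of $y_j$. The group $U_0\cap V_j$ preserves $\Omega_j$, and contains every element of $\Gamma_0$ which takes some point of $\Omega_j$ into $\Omega_j$. Since $\Gamma_0$ acts properly and cocompactly, the number of orbits and the orders of the stabilizers for the action of $U_0\cap V_j$ on $\Omega_j$ are bounded independently of $j$. So $|U_0\cap V_j|$ lies between two positive constant multiples of $m^{ej}$. This proves condition (3), and shows that $\delta(H)=m^e$.

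Conversely, take a lamp system of degree $\delta\geq 2$ with a frame as in Lemma \ref{lemma:frame}(2). Let $T_1=\coprod_iH/U_i$, where $gU_i$ has height $i$ and predecessor $gU_{i-1}$. Let $T_2=\coprod_jH/V_j$, where $gV_j$ has height $-j$ and predecessor $gV_{j+1}$. These are trees in which every vertex has $\delta$ successors. Let $H$ act by left multiplication, and let the generator of $\Z$ act by $gU_i\mapsto\alpha(g)U_{i+1}$ and $gV_j\mapsto\alpha(g)V_{j+1}$. The resulting action on $DL_2(\delta)$ is vertex transitive because $H=VU$, and the vertex $(U,V)$ has finite stabilizer $U\cap V$. Hence $H\rtimes_\alpha\Z$ is finitely generated and quasi-isometric to $DL_2(\delta)$.
\end{proof}

\section{Constructing lamp systems from subshifts}
\label{sec:subshifts}

The first example of a lamp system is $\bigoplus_\Z F$ with the shift, for a finite group $F$; its degree is $|F|$. In this section we construct a second family.

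A {\em subshift} is a closed set $X$ of bi-infinite sequences over a finite alphabet with $\sigma(X)=X$, where $(\sigma x)_i=x_{i+1}$. It is {\em minimal} if every orbit is dense. Let $p_X(n)$ be the number of words of length $n$ which occur in $X$. The {\em extension graph} of such a word $w$ is the bipartite graph with a left vertex for each letter $a$ such that $aw$ occurs, a right vertex for each letter $b$ such that $wb$ occurs, and an edge from $a$ to $b$ when $awb$ occurs. Summing over the words of length $n$ gives
\begin{equation}\label{eq:euler}
\sum_{w}\bigl(\#\text{edges}-\#\text{vertices}+1\bigr)=p_X(n+2)-2p_X(n+1)+p_X(n).
\end{equation}

\begin{definition}[\cite{DP}]
A subshift is {\em eventually dendric} if the extension graph of every sufficiently long word occurring in it is a tree.
\end{definition}

In this case \eqref{eq:euler} shows that $p_X(n+1)-p_X(n)$ is eventually a constant $\kappa(X)$, which is positive when $X$ is infinite. Sturmian subshifts are eventually dendric \cite{BDD}, with $\kappa(X)=1$.

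For a finite group $F$, let $C(X,F)$ be the group of continuous maps $X\to F$, and let $C[i,j]$ be the subgroup of maps which depend only on $x_i\cdots x_j$. A continuous map $c:X\to\Aut(F)$, which may well be trivial, defines an automorphism of $C(X,F)$ by
$$(\alpha_cf)(x)=c(x)\bigl(f(\sigma x)\bigr).$$
Observe that
\begin{equation}\label{eq:move}
\alpha_c\bigl(C[i-1,j-1]\bigr)=C[i,j]\quad\text{if $c$ depends only on $x_i\cdots x_j$.}
\end{equation}

\begin{theorem}\label{thm:dendric}
If $X$ is eventually dendric, then $(C(X,F),\alpha_c)$ is a lamp system of degree $|F|^{\kappa(X)}$. In particular, if $X$ is infinite and $F$ is nontrivial, then $C(X,F)\rtimes_{\alpha_c}\Z$ is quasi-isometric to $F\wr\Z$.
\end{theorem}

\begin{proof}
Choose $r$ so that $c$ depends only on $x_{-r}\cdots x_r$ and all words of length at least $2r$ have trees as extension graphs. An $F$-valued function on the edges $(a,b)$ of a bipartite tree can be written in the form $f_1(a)f_2(b)$, by solving for $f_1$ and $f_2$ outwards from a root. Therefore $C[i,j+1]=C[i,j]\,C[i+1,j+1]$ whenever $j-i\geq2r$. Using this with $j=r+n-1$ and $i=-r,\dots,n-r-1$ in turn, we obtain for $n\geq1$
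$$C[-r,r+n]=C[-r,r+n-1]\;C[n-r,n+r].$$

Put $A=C[-r,r]$ and $c_n(x)=c(x)c(\sigma x)\cdots c(\sigma^{n-1}x)$. The map $c_n$ depends only on $x_{-r}\cdots x_{r+n-1}$. Applying it pointwise is thus an automorphism of $C(X,F)$ which preserves the first two groups in the last display, and it carries the third to $A_n$. By induction $A_{[0,n]}=C[-r,r+n]$, and then $A_{[-n,n]}=C[-r-n,r+n]$ by \eqref{eq:move}. So $A$ is a lamp, and $|A_{[0,n]}|=|F|^{p_X(n+2r+1)}$ gives the degree. The last statement follows from Proposition \ref{prop:dictionary}.
\end{proof}

\begin{definition}\label{def:basic}
A lamp system is {\em basic} if it is isomorphic to one of the following:
\begin{itemize}
\item $\bigoplus_\Z S$ with the shift, where $S$ is a finite simple group, abelian or not. The degree is $|S|$.
\item $(C(X,S),\alpha_c)$, where $S$ is a nonabelian finite simple group and $X$ is an infinite, minimal, eventually dendric subshift. The degree is $|S|^{\kappa(X)}$.
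\end{itemize}
\end{definition}

\begin{lemma}\label{lemma:simple}
A nonabelian basic system has no proper nontrivial invariant normal subgroup. For $C(X,S)$, the same holds with $\alpha_c^k$ in place of $\alpha_c$ whenever $\sigma^k$ is minimal.
\end{lemma}

\begin{proof}
For a nonempty clopen set $O\subseteq X$, let $S_O\cong S$ be the group of maps which are constant on $O$ and trivial elsewhere. Let $N$ be a nontrivial normal subgroup, and choose $f\in N$ and $O$ so that $f$ is a nontrivial constant on $O$. For every nonempty clopen $O_1\subseteq O$ we have $1\neq[f,S_{O_1}]\leq N\cap S_{O_1}$, so $S_{O_1}\leq N$. Thus $N$ contains all maps supported in $O$. If $\alpha_c^k(N)=N$, the same is true of each $\sigma^{kj}(O)$, and finitely many of these sets cover $X$. The proof for $\bigoplus_\Z S$ is the same, with $O$ a point of $\Z$.
\end{proof}

\begin{corollary}\label{cor:sturmian}
There are continuum many pairwise nonisomorphic groups which act properly and vertex transitively on $DL_2(60)$, and in which every proper quotient of every finite index subgroup is cyclic.
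\end{corollary}

\begin{proof}
Let $X\subseteq\{0,1\}^\Z$ be Sturmian, so that all nonzero powers of $\sigma$ are minimal. Let $S$ be the alternating group of order $60$, let $H=C(X,S)$ with $c$ trivial, and let $\Gamma_X=H\rtimes\Z$. The action is given by Proposition \ref{prop:dictionary}. The centralizer of $H$ in $\Gamma_X$ is trivial, since $H$ has trivial center and its inner automorphisms preserve supports. By Lemma \ref{lemma:simple}, every nontrivial normal subgroup of $H\rtimes k\Z$ therefore contains $H$, for each $k \geq 1$. It follows that these are the only finite index subgroups of $\Gamma_X$, and that their proper quotients are cyclic.

For $a=0,1$ let $S(a)=S_{\{x_0=a\}}$. A word $w_0\cdots w_n$ occurs in $X$ exactly when the iterated commutator $[S(w_0),\alpha S(w_1),\dots,\alpha^nS(w_n)]$ is nontrivial. So $X$ is determined by the kernel of the natural map $S*S*\Z\to\Gamma_X$. A countable group receives only countably many homomorphisms from $S*S*\Z$, while there are continuum many Sturmian subshifts.
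\end{proof}

\section{Finite quotients of lamp systems}
\label{sec:quotients}

Nothing in the definition of a lamp system obviously provides even one proper normal subgroup. The following theorem provides many, and is the main step towards the structure theorem.

\begin{theorem}\label{thm:quotients}
An infinite lamp system has infinitely many subgroups of some finite index.
\end{theorem}

Throughout this section $H$ is an infinite lamp system with a frame $(U,V)$ and degree $\delta\geq2$, and $\mu=\delta!$. For any group $G$, let $R(G)$ be the intersection of $G'$ with all normal subgroups of $G$ of index at most $\mu$, and let $R^k$ denote the $k$-fold iterate of $R$. Every homomorphism $G\to Q$ maps $R(G)$ into $R(Q)$. In particular $R(G)$ is characteristic, and $R$ preserves inclusions. Since the action of $U_i$ on $U_i/U_{i+1}$ has kernel of index at most $\mu$, we have
\begin{equation}\label{eq:RU}
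R(U_i)\leq U_{i+1}.
\end{equation}

We need two lemmas about $R$. The first says that in a large finite group the indices of the subgroups $R^k(G)$ grow faster than exponentially. The second says that in a lamp system $R$ can be computed locally.

\begin{lemma}\label{lemma:finite}
Let $b\geq2$ be an integer. Let $G$ be a finite group whose composition factors have order at most $\mu$, and suppose that $[G:R^k(G)]\leq b^k$ for all $k$. Then $|G|$ is bounded in terms of $b$.
\end{lemma}

\begin{proof}
The condition on composition factors passes to normal subgroups and quotients, and a nontrivial group $Q$ which satisfies it has $R(Q)\neq Q$. Write $G_k=R^k(G)$, and choose $\ell$ with $2^\ell\geq(b^3)!$. The product of the $\ell$ indices $[G_k:G_{k+2}]$ for $k=\ell,\ell+2,\dots,3\ell-2$ is at most $b^{3\ell}$. So $[G_k:G_{k+2}]\leq b^3$ for one of these values of $k$.

The image $Q$ of $G$ in $\Aut(G_k/G_{k+2})$ has order at most $2^\ell$, and hence $R^\ell(Q)=1$. Thus $G_\ell$ acts trivially on $G_k/G_{k+2}$. Since $G_k\leq G_\ell$, the group $G_k/G_{k+2}$ is abelian. Then $G_{k+1}\leq G_k'\leq G_{k+2}=R(G_{k+1})$, which forces $G_{k+1}=1$. Therefore $|G|\leq b^{3\ell}$.
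\end{proof}

\begin{lemma}\label{lemma:local}
For every invariant subgroup $K\leq H$ there is $r\geq1$ such that
$$R(K)\cap U_{i+r}\leq R(K\cap U_i)\quad\text{for all } i.$$
\end{lemma}

\begin{proof}
We first check that $R(K)=\bigcup_rR(K\cap U_{-r})$. Let $g\in R(K)$. Then $g\in K'$, so $g\in(K\cap U_{-r})'$ for large $r$. If $g$ were in none of the groups $R(K\cap U_{-r})$, then for every large $r$ it would survive under a homomorphism from $K\cap U_{-r}$ to a group of order at most $\mu$. A subsequence of these homomorphisms has a common target and converges pointwise on the countable group $K$, and the limit contradicts $g\in R(K)$.

Now apply Lemma \ref{lemma:frame}(1) to the frame induced on $R(K)$. It gives a finite subgroup $B\leq R(K)$ such that $R(K)\cap U_0$ is generated by the groups $\alpha^j(B)$ with $j\geq0$. Choose $r \geq 1$ with $B\leq R(K\cap U_{-r})$. For $j\geq0$ we have $\alpha^j(B)\leq R(K\cap U_{j-r})\leq R(K\cap U_{-r})$. This proves the lemma for $i=-r$, and powers of $\alpha$ give the other values of $i$.
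\end{proof}

We also use two theorems of P.~Hall \cite{H}, the second of which is not needed until Section \ref{sec:solvable}.
\begin{itemize}
\item[(H1)] Let $W=W_0\geq W_1\geq\dots\geq W_m=1$ be a chain of subgroups, not necessarily normal. If $D\leq\Aut(W)$ satisfies $[W_i,D]\leq W_{i+1}$ for all $i<m$, then $D$ is nilpotent.
\item[(H2)] If $N$ is a nilpotent normal subgroup of $G$ and $G/N'$ is nilpotent, then $G$ is nilpotent.
\end{itemize}
Call a subgroup of $H$ {\em cofinite} if it is invariant, normal and of finite index.

\begin{proof}[Proof of Theorem \ref{thm:quotients}]
Suppose that $H$ has only finitely many subgroups of each finite index. We begin with two observations about a cofinite subgroup $K$.

First, $R(K)$ is cofinite. Indeed, $K$ also has finitely many subgroups of each finite index, so it is enough to see that $K/K'$ is finite. This abelian group is generated by the translates of a lamp, and so has finite exponent. It is therefore a direct sum of cyclic groups of bounded order, and there can be only finitely many summands.

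Second, $KU_m=H$ for every $m$. Indeed, the images of the $U_m$ in the finite group $H/K$ are nested, have the same order, and exhaust it. It follows that for every subgroup $L$ containing $K$,
\begin{equation}\label{eq:dedekind}
L=K(L\cap U_m)\quad\text{and}\quad L\cap U_i=(K\cap U_i)(L\cap U_m)\ \text{ for } i\leq m.
\end{equation}

For $n\geq1$ let $\rho_n:U_0\to\Sym(U_0/U_n)$ be the action on cosets. Its image lies in an iterated wreath product of copies of $\Sym(\delta)$, so the composition factors of each of its subgroups have order at most $\mu$. Taking $L=H$ in \eqref{eq:dedekind} shows that $\rho_n(K\cap U_0)$ is transitive for every cofinite $K$.

Let $H_0=R(H)$. Since $H_0/H_0'$ is finite and $H$ is locally finite, there is a finite subgroup $B$ with $BH_0'=H_0$. A subgroup of a nilpotent group which maps onto the abelianization is the whole group, so $B$ maps onto every nilpotent quotient of $H_0$. The lower central series of $H_0$ therefore stops at a cofinite subgroup $H_1$, which lies in the kernel of every homomorphism from $H_0$ to a nilpotent group.

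\smallskip
{\bf Claim.} For every $n$ we have $\rho_n(H_1\cap U_m)=1$ for all large $m$.
\smallskip

To prove the claim, let $K=R^n(H)$, a cofinite subgroup contained in $H_0$. Applying Lemma \ref{lemma:local} $n$ times gives $m\geq n$ with $K\cap U_m\leq R^n(U_0)$. The latter group is normal in $U_0$ and lies in $U_n$ by \eqref{eq:RU}. Hence $\rho_n(K\cap U_m)=1$.

Let $r$ be the constant of Lemma \ref{lemma:local} for $H$, and put $D=H_0\cap U_{m+r}$. For $0\leq i<m$ we have $D\leq R(U_i)$, so $[U_i,D]\leq R(U_i)\leq U_{i+1}$. As $K$ is normal,
$$[K\cap U_i,D]\leq K\cap U_{i+1}.$$
Thus $\rho_n(D)$ acts by conjugation on $W=\rho_n(K\cap U_0)$, and the chain of subgroups $\rho_n(K\cap U_i)$, $0\leq i\leq m$, satisfies the hypothesis of (H1). This action is faithful, because $\rho_n(D)$ fixes the coset $U_n$, and a permutation which fixes a point and centralizes a transitive group is trivial. So $\rho_n(D)$ is nilpotent.

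By \eqref{eq:dedekind} we have $H_0/K\cong D/(D\cap K)$, and $\rho_n$ is trivial on $D\cap K$. The restriction of $\rho_n$ to $D$ therefore extends to a homomorphism from $H_0$ to the nilpotent group $\rho_n(D)$. This homomorphism kills $H_1$, so $\rho_n(H_1\cap U_{m+r})=1$, and the claim is proved.

\smallskip
Now let $s$ be the constant of Lemma \ref{lemma:local} for $H_1$, and note that it does not depend on $n$. Fix $n$ and put $G_i=\rho_n(H_1\cap U_i)$ for $i\geq0$. Apply \eqref{eq:dedekind} with $K=R(H_1)$, $L=H_1$ and $m$ large. By the claim we obtain $G_i=\rho_n(R(H_1)\cap U_i)$, and hence
$$G_{i+s}=\rho_n\bigl(R(H_1)\cap U_{i+s}\bigr)\leq\rho_n\bigl(R(H_1\cap U_i)\bigr)\leq R(G_i).$$
It follows that $[G_0:R^k(G_0)]\leq[G_0:G_{ks}]\leq\delta^{ks}$ for all $k$. By Lemma \ref{lemma:finite}, the order of $G_0$ is bounded independently of $n$. But $G_0$ is transitive on a set with $\delta^n$ elements, a contradiction.
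\end{proof}

\section{Composition series}
\label{sec:series}

We now show that the basic systems of Definition \ref{def:basic} are the only infinite building blocks.

\begin{theorem}\label{thm:series}
Every lamp system $H$ has a series of invariant subgroups
$$1=H_0\trianglelefteq H_1\trianglelefteq\dots\trianglelefteq H_k=H$$
in which each factor is finite or basic. The basic factors are unique up to isomorphism and order, and the product of their degrees is $\delta(H)$.
\end{theorem}

A finite direct product of lamp systems is a lamp system, so every finite list of basic systems is the list of factors of one. Proposition \ref{prop:dictionary} thus yields the following.

\begin{corollary}\label{cor:main}
Let $\Gamma$ be a finitely generated group quasi-isometric to $L_q$. Then $\Gamma$ has a finite index subgroup $H\rtimes\Z$, where $H$ has a finite invariant subnormal series with finite or basic factors, and the product of the degrees of the basic factors has a common power with $q$. Every list of basic systems satisfying this numerical condition arises from some $\Gamma$. In all cases $H$ has finite exponent, and $\Gamma$ satisfies a nontrivial law.
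\end{corollary}

To prove Theorem \ref{thm:series} we must recognize the nonabelian factors. For the next three statements, let $S$ be a nonabelian finite simple group, and give the full product $S^\Z$ the automorphism $(\alpha f)(i)=f(i+1)$. Let $J\leq S^\Z$ be an infinite invariant subgroup which is a lamp system, and assume that the evaluations $\ev_i:J\to S$ are onto.

A finite subgroup $B\leq J$ partitions $\Z$ into finitely many classes, according to the kernel of $\ev_i|_B$. We call a class $P$ a {\em cell} of $B$ if $\ev_i(B)=S$ for one, and hence every, $i\in P$. A {\em gap} of $P$ is a pair $a<b$ of consecutive elements of $P$, and its length is $b-a$.

\begin{lemma}\label{lemma:cell}
If $P$ is a cell of $B$, then $B$ has a subgroup $E$ on which $\ev_i$ is an isomorphism onto $S$ for $i\in P$, and is trivial for $i\notin P$.
\end{lemma}

\begin{proof}
Let $N$ be the kernel corresponding to $P$, and let $N_1,\dots,N_k$ be the other kernels. Each $N_j$ has index at most $|S|=[B:N]$, so it is not contained in $N$, and therefore maps onto the simple group $B/N$. Since $S$ is perfect, the iterated commutator $[B,N_1,\dots,N_k]$ also maps onto $B/N$. Hence so does the larger group $E=B\cap N_1\cap\dots\cap N_k$, and $E\cap N=1$.
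\end{proof}

\begin{lemma}\label{lemma:gaps}
The gaps of any cell $P$ have bounded length.
\end{lemma}

\begin{proof}
Let $E$ be as in Lemma \ref{lemma:cell}. The translates of $E$ generate an invariant subgroup of $J$, which by Lemma \ref{lemma:closure} has a lamp $A$ containing $E$. There is $r$ such that every element of $A$ is supported within distance $r$ of $P$. Define the type of a gap $a<b$ to be the list of the restrictions to $A$ of the evaluations at $a,\dots,a+r$ and at $b-r,\dots,b$. There are finitely many types. If the lengths are unbounded, we can find gaps $a<b$ and $a'<b'$ of the same type with
$$n=b-a>2r\qquad\text{and}\qquad b'-a'>n+r.$$

Choose $u,v\in E$ with $[u(a),v(b)]\neq1$, and let $f=[u,\alpha^nv]$. Then $f(i)=[u(i),v(i+n)]$, so $f(a)\neq1$. On the other hand $f(a')=f(b'-n)=1$, since neither $a'+n$ nor $b'-n$ lies in $P$.

As $A_{[0,n]}$ is a subgroup, it contains $f$. So there are $f_0,\dots,f_n\in A$ with
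$$f(i)=f_0(i)f_1(i+1)\cdots f_n(i+n)\quad\text{for all } i.$$
At $i=a$, let $\lambda$ be the product of the first $r+1$ factors and $\nu$ the product of the last $r+1$. The factors between them are trivial, so $f(a)=\lambda\nu$. At $i=a'$ the first $r+1$ factors are the same as at $i=a$ and all the others are trivial, so $\lambda=f(a')=1$. In the same way $\nu=f(b'-n)=1$. This contradicts $f(a)\neq1$.
\end{proof}

\begin{proposition}\label{prop:recognize}
Either $J$ contains $\bigoplus_\Z S$, or $J$ is a basic system of the form $(C(X,S),\alpha_c)$.
\end{proposition}

\begin{proof}
\textbf{Case 1.} Some cell $P$ of some finite subgroup $B$ has a least or a greatest element. The two possibilities are symmetric, so let $a$ be the least element, and let $n$ bound the lengths of the gaps of $P$. Suppose that $i$ lies in the same cell as $a$ for the finite group generated by $\alpha^{-k}(B)$, $0\leq k\leq n$. Then $i-k$ and $a-k$ lie in the same class for $B$ when $0\leq k\leq n$. Hence $i\in P$ and $i-1,\dots,i-n\notin P$, which forces $i=a$. Thus $\{a\}$ is a cell, and $J$ contains $\bigoplus_\Z S$ by Lemma \ref{lemma:cell} and invariance.

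\textbf{Case 2.} Every cell is unbounded in both directions. By Lemma \ref{lemma:gaps}, each cell then meets every sufficiently long interval. Let $A$ be a standard lamp for $J$. After replacing $A$ by $A_{[0,m]}$ for a large $m$, we may assume that $A$ has a cell. After a second such replacement, we may assume that $\ev_i(A)=S$ for all $i$.

Let $z_i$ be the kernel of $\ev_i$ on $A_{[0,1]}$. Then $z=(z_i)$ is a sequence over a finite alphabet; let $X$ be the closure of its orbit. For $n \geq 1$, the kernel of $\ev_i$ on $A_{[0,n]}$ determines the word $z_i\cdots z_{i+n-1}$. This has two consequences. First, the set of positions at which a given subword of $z$ occurs contains a cell, so $z$ is uniformly recurrent and $X$ is minimal. Second, $A_{[0,n]}$ has at least $p_X(n)$ cells, and Lemma \ref{lemma:cell} gives
\begin{equation}\label{eq:lower}
|A_{[0,n]}|\geq|S|^{p_X(n)}.
\end{equation}

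For each letter $a$ choose a surjection $\psi_a:A_{[0,1]}\to S$ with kernel $a$. There are $\theta_i\in\Aut(S)$ with $\ev_i=\theta_i\psi_{z_i}$ on $A_{[0,1]}$. For $f\in A$, the identity $\ev_i(\alpha f)=\ev_{i+1}(f)$ becomes
$$\psi_{z_i}(\alpha f)=\theta_i^{-1}\theta_{i+1}\bigl(\psi_{z_{i+1}}(f)\bigr).$$
Since $\psi_{z_{i+1}}(A)=S$, the automorphism $\theta_i^{-1}\theta_{i+1}$ is determined by $z_iz_{i+1}$. We may therefore write it as $c(\sigma^iz)$, where $c:X\to\Aut(S)$ depends only on $x_0x_1$.

Regard $C(X,S)$ as a subgroup of $S^\Z$ by evaluating along the dense orbit $(\sigma^iz)$. For $f\in J$ define $\hat f(i)=\theta_i^{-1}(f(i))$. Then $\widehat{\alpha f}(i)=c(\sigma^iz)(\hat f(i+1))$, and for $f\in A_{[0,1]}$ we have $\hat f(i)=\psi_{z_i}(f)$, so that $\hat f\in C[0,0]$. Hence $f\mapsto\hat f$ is an equivariant embedding of $J$ in $(C(X,S),\alpha_c)$, and we identify $J$ with its image.

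We have $A_{[0,1]}\leq C[0,0]$, and $\alpha_c(C[0,n-1])\leq C[0,n]$ for $n\geq1$. By induction $A_{[0,n]}\leq C[0,n-1]$, and equality holds by \eqref{eq:lower}. Now \eqref{eq:move} gives
$$A_{[-k,n]}=C[-k,n-1]\qquad\text{for } k\geq0,\ n\geq1.$$
Thus $J=C(X,S)$, and $X$ is infinite because $J$ is.

It remains to examine the extension graph of a word $w$ of length $n\geq1$. By \eqref{eq:standard} we have $A_{[-1,n]}\cap A_{[0,n+1]}=A_{[0,n]}$, that is,
$$C[-1,n-1]\cap C[0,n]=C[0,n-1].$$
Choose a component of the graph. Consider the map which takes a fixed nontrivial value when $x_0\cdots x_{n-1}=w$ and the edge $(x_{-1},x_n)$ lies in this component, and is trivial otherwise. It belongs to the left side, hence to the right side, and so the component is the whole graph. As all these graphs are connected, every summand in \eqref{eq:euler} is nonnegative. But $|S|^{p_X(n)}=|A|\,\delta(J)^n$ for $n\geq1$ by \eqref{eq:standard}, so the right side of \eqref{eq:euler} is zero. Each of the graphs is therefore a tree, and $X$ is eventually dendric.
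\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:series}]
We prove existence by induction on $\delta(H)$, and may assume that $H$ is infinite. It is enough to find invariant subgroups $N\trianglelefteq M\trianglelefteq K\trianglelefteq H$ with $M/N$ basic, since by Lemma \ref{lemma:closure} the lamp systems $N$, $K/M$ and $H/K$ then have smaller degree.

By Theorem \ref{thm:quotients}, the set $\Hom(H,\Sym(n))$ is infinite for some $n$. Among all pairs consisting of a cofinite subgroup $K$ and a finite group $S$ with $\Hom(K,S)$ infinite, choose one with $|S|$ least. We claim that $S$ is simple. Otherwise let $S_1$ be a proper nontrivial normal subgroup. The set $\Hom(K,S/S_1)$ is finite, so the intersection $K_1$ of the kernels of its elements is cofinite. Restriction gives a finite-to-one map $\Hom(K,S)\to\Hom(K_1,S_1)$, contradicting the choice of $S$.

Suppose that $S=\Z_p$. Then $K/K'K^p$ is an infinite, finitely generated module over the principal ideal domain $\F_p[t,t^{-1}]$, with $t$ acting as $\alpha$. Finitely generated torsion modules over this ring are finite, so there is a free quotient of rank one. This quotient of $K$ is the basic system $\bigoplus_\Z\Z_p$.

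Suppose that $S$ is nonabelian, and let $A$ be a lamp for $K$. The map $\phi\mapsto(\phi\alpha^i|_A)_{i\in\Z}$ identifies $\Hom(K,S)$ with an infinite subshift over the alphabet $\Hom(A,S)$. An infinite subshift has words of every length with two different left extensions. By compactness it has two distinct points which agree at all positive positions, and these cannot both be periodic. So there is $\phi$ such that the homomorphisms $\phi\alpha^i$ are all distinct. They have the same image, which is $S$ by the choice of $S$. Let $J$ be the image of the equivariant homomorphism
$$K\to S^\Z,\qquad g\mapsto\bigl(\phi(\alpha^ig)\bigr)_{i\in\Z}.$$
It is a lamp system, and it is infinite because its evaluations are distinct. By Proposition \ref{prop:recognize}, either $J$ is basic or it contains the basic system $\bigoplus_\Z S$, necessarily as a normal subgroup. This completes the induction.

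The formula for the degree follows from Lemma \ref{lemma:closure}. For uniqueness, Schreier's theorem for groups with operators gives isomorphic refinements of any two series, so it suffices to see that refining a series does not change its infinite factors. A nonabelian basic factor has no proper refinement, by Lemma \ref{lemma:simple}. A nonzero invariant subgroup of $\F_p[t,t^{-1}]$ is an ideal, which has finite index and is again free of rank one.
\end{proof}

\section{Solvability and nilpotence}
\label{sec:solvable}

We conclude by determining the values of $q$ for which the geometry of $DL_2(q)$ forces a group to be virtually solvable, and those for which it forces more.

\begin{theorem}\label{thm:solvable}
Let $q\geq2$.
\begin{enumerate}
\item All finitely generated groups quasi-isometric to $L_q$ are virtually solvable if and only if no nonabelian finite simple group has order dividing a power of $q$.
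\item All finitely generated groups quasi-isometric to $L_q$ are virtually nilpotent-by-cyclic if and only if $q$ is a power of a prime $p$. In that case each of them has a finite index subgroup $P\rtimes\Z$, where $P$ is a nilpotent $p$-group of finite exponent.
\end{enumerate}
\end{theorem}

Burnside's $p^aq^b$ theorem and the Feit-Thompson theorem give the following special cases.

\begin{corollary}
If $q$ is odd or has at most two prime divisors, then every finitely generated group quasi-isometric to $L_q$ is virtually solvable. The least $q$ for which this conclusion fails is $30$.
\end{corollary}

Nilpotence comes from comparing the linear growth of dimension given by \eqref{eq:standard} with the exponential lower bound in the next lemma.

\begin{lemma}\label{lemma:monomial}
Let $y_1,\dots,y_k$ be commuting linear operators on a vector space $M$, with $y_i^e=0$ for all $i$ and $y_1\cdots y_k\neq0$. Then $\dim M\geq2^{k/e}$.
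\end{lemma}

\begin{proof}
Choose $v$ with $y_1\cdots y_kv\neq0$. Order the monomials in $k$ variables by degree, and lexicographically within each degree. Let $y^a$ be the largest of the finitely many monomials with $y^av\neq0$. Its degree is at least $k$ and its exponents are less than $e$, so it involves at least $k/e$ variables and has at least $2^{k/e}$ divisors $y^b$. The vectors $y^bv$ are linearly independent. Indeed, if $y^b$ is the smallest monomial appearing in a nontrivial relation, then $y^{a-b}$ kills every other term of the relation, and leaves a nonzero multiple of $y^av$.
\end{proof}

\begin{proposition}\label{prop:nilpotent}
A lamp system $P$ which is a $p$-group is nilpotent and has finite exponent.
\end{proposition}

\begin{proof}
The factors in Theorem \ref{thm:series} are finite $p$-groups or elementary abelian, so $P$ is solvable and has finite exponent $e$, a power of $p$. Both $P'$ and $P/P''$ are lamp systems. By (H2) and induction on the derived length, we may assume that $P$ is metabelian. Write $P'$ additively, as a module over the commutative ring $\Z[P/P']$, and let $I$ be the augmentation ideal. The submodules $I^kP'$ are the terms of the lower central series of $P$.

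We first show that this series stops. By Lemma \ref{lemma:closure} all but finitely many of its factors are finite, so it has a term $N=I^kP'$ with $IN/I^2N$ finite. There is then a finite subgroup $B\leq P/P'$ with $IN=I_BN+I^2N$, where $I_B$ is the ideal generated by the elements $b-1$ for $b\in B$. By commutativity and induction,
$$I^jN=I_B^jN+I^{j+1}N\quad\text{for all } j\geq1.$$
The augmentation ideal of $\Z_e[B]$ is nilpotent, so $I_B^jN=0$ for some $j$. Thus $M=I^jN$ satisfies $[M,P]=M$.

Suppose that $M\neq0$. Since $M$ has finite exponent, $pM\neq M$. Passing to $P/pM$, we may assume that $M$ is a nonzero vector space over $\F_p$. Fix a frame for $P$, and write $K[i,j]=K\cap U_i\cap V_j$ for an invariant subgroup $K$. Let $M[0,n]$ be a standard lamp for $M$, with $n \geq 1$. As it is finite and $M=[M,P]$, there is $r\geq n$ with
$$M[0,n]\leq\bigl[M[-r,r],P[-r,r]\bigr].$$
Put $M^{(k)}=M[-kr,kr]$ and $P^{(k)}=P[-kr,kr]$ for $k\geq1$. By \eqref{eq:standard}, the group $M^{(k)}$ is generated by the translates $\alpha^i(M[0,n])$ with $-kr\leq i\leq kr-n$. Hence $M^{(k)}\leq[M^{(k+1)},P^{(k+1)}]$.

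Since $M^{(1)}\neq0$, iterating this inclusion gives $g_1,\dots,g_k\in P^{(k+1)}$ such that $(g_1-1)\cdots(g_k-1)$ is nonzero on $M^{(k+1)}$. The operators $g_i-1$ commute, and $(g_i-1)^e=g_i^e-1=0$. So $\dim M^{(k+1)}\geq2^{k/e}$ for every $k$, by Lemma \ref{lemma:monomial}. But this dimension grows linearly in $k$, by \eqref{eq:standard}. Therefore $M=0$, and $P$ is nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:solvable}]
Let $\Gamma$ be quasi-isometric to $L_q$, and let $H\rtimes\Z$ be a finite index subgroup as in Proposition \ref{prop:dictionary}. If $S$ is the simple group in a basic factor of $H$, then $|S|$ divides $\delta(H)$, which divides a power of $q$. Under the condition in (1), every factor in Theorem \ref{thm:series} is therefore finite or abelian. Virtual solvability is preserved by extensions, so $\Gamma$ is virtually solvable.

Suppose that $q$ is a power of $p$. Then so is $\delta(H)$. If $A$ is a standard lamp, \eqref{eq:standard} shows that a Sylow $p$-subgroup of $A_{[-n,n]}$ has index at most $|A|$. So there is a homomorphism $A_{[-n,n]}\to\Sym(|A|)$ whose kernel is a $p$-group. A subsequence of these converges pointwise to a homomorphism $H\to\Sym(|A|)$ whose kernel is a $p$-group. Hence the largest normal $p$-subgroup $P$ of $H$ has finite index. It is invariant, so $P\rtimes\Z$ has finite index in $\Gamma$, and Proposition \ref{prop:nilpotent} applies to $P$.

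For the converses, we first observe that if $F$ is finite, then every finite index subgroup of $\bigoplus_\Z F$ contains a copy of $F$. Indeed, a homomorphism from $\bigoplus_\Z F$ to a finite group has the same restriction to infinitely many coordinates, and the diagonal copy of $F$ in $|F|$ of these coordinates lies in its kernel. So $F\wr\Z$ is virtually solvable only if $F$ is solvable, and virtually nilpotent-by-cyclic only if $F$ is nilpotent.

Now any finite group $F_0$ whose order divides $q^k$ is a direct factor of a group $F$ of order $q^k$, and $F\wr\Z$ is quasi-isometric to $L_q$. If the condition in (1) fails, take $F_0$ to be nonabelian and simple. If $q$ has distinct prime divisors $p$ and $\ell$, take $F_0=\Z_p\wr\Z_\ell$, which is not nilpotent.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BNW} L. Bartholdi, M. Neuhauser and W. Woess, {\em Horocyclic products of trees}, J. Eur. Math. Soc. 10 (2008), 771--816.

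\bibitem{BDD} V. Berth\'e, C. De Felice, F. Dolce, J. Leroy, D. Perrin, C. Reutenauer and G. Rindone, {\em Acyclic, connected and tree sets}, Monatsh. Math. 176 (2015), 521--550.

\bibitem{CFK} Y. de Cornulier, D. Fisher and N. Kashyap, {\em Cross-wired lamplighter groups}, New York J. Math. 18 (2012), 667--677.

\bibitem{DFG} F. Dahmani, K. Fujiwara and V. Guirardel, {\em Solvable groups of interval exchange transformations}, Ann. Fac. Sci. Toulouse Math. (6) 29 (2020), 595--618.

\bibitem{DL} R. Diestel and I. Leader, {\em A conjecture concerning a limit of non-Cayley graphs}, J. Algebraic Combin. 14 (2001), 17--25.

\bibitem{DP} F. Dolce and D. Perrin, {\em Eventually dendric shift spaces}, Ergodic Theory Dynam. Systems 41 (2021), 2023--2048.

\bibitem{Dy} A. Dyubina, {\em Instability of the virtual solvability and the property of being virtually torsion-free for quasi-isometric groups}, Internat. Math. Res. Notices 2000, no. 21, 1097--1101.

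\bibitem{EFW1} A. Eskin, D. Fisher and K. Whyte, {\em Coarse differentiation of quasi-isometries I: Spaces not quasi-isometric to Cayley graphs}, Ann. of Math. (2) 176 (2012), 221--260.

\bibitem{EFW2} A. Eskin, D. Fisher and K. Whyte, {\em Coarse differentiation of quasi-isometries II: Rigidity for Sol and lamplighter groups}, Ann. of Math. (2) 177 (2013), 869--910.

\bibitem{FM} B. Farb and L. Mosher, {\em Quasi-isometric rigidity for the solvable Baumslag-Solitar groups, II}, Invent. Math. 137 (1999), 613--649.

\bibitem{GW1} H. Gl\"ockner and G. A. Willis, {\em Classification of the simple factors appearing in composition series of totally disconnected contraction groups}, J. Reine Angew. Math. 643 (2010), 141--169.

\bibitem{GW2} H. Gl\"ockner and G. A. Willis, {\em Locally pro-$p$ contraction groups are nilpotent}, J. Reine Angew. Math. 781 (2021), 85--103.

\bibitem{GHM} M. Gr\"uninger, M. Horn and B. M\"uhlherr, {\em Moufang twin trees of prime order}, Adv. Math. 302 (2016), 1--24.

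\bibitem{H} P. Hall, {\em Some sufficient conditions for a group to be nilpotent}, Illinois J. Math. 2 (1958), 787--801.

\bibitem{J} B. L. Jeffers, {\em Structure of cross-wired lamplighter groups}, arXiv:2209.04085.

\bibitem{K} B. Kitchens, {\em Expansive dynamics on zero-dimensional groups}, Ergodic Theory Dynam. Systems 7 (1987), 249--261.

\bibitem{OAI} OpenAI, {\em Quasi-isometric recognition of virtually polycyclic groups}, preprint, 2026, github.com/openai/math.

\bibitem{ST} M. Stein and J. Taback, {\em Metric properties of Diestel-Leader groups}, Michigan Math. J. 62 (2013), 365--386.

\bibitem{Y} N. Yang, {\em Cross-wired lamplighter groups and linearity of automata groups}, arXiv:1511.02550.

\end{thebibliography}

\end{document}
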